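\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
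\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frem}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}

\begin{document}

\title[Eigenforms at all points of the big Hecke algebra]{On the existence of eigenforms at all points of the big Hecke algebra: the case of definite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $U$ a definite unitary group of any rank over a totally real field other than $\bQ$. We show that every system of eigenvalues of the big $p$-adic Hecke algebra of $U$, with values in any complete Noetherian local domain, belongs to a non-zero $p$-adic eigenform. There is no assumption on the residual Galois representation, the tame level or the ramification at $p$. We obtain the same result for $p=2$ if $U$ is split above $2$, and for almost all $p$ for any reductive group which is compact at infinity and whose classical eigenforms have Galois representations.
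\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number and $E$ a sufficiently large finite extension of $\bQ_p$, with integer ring $\cO$, uniformizer $\varpi$ and residue field $k$. Let $G$ be a connected reductive group over $\bQ$ such that $G(\bR)$ is compact. For an open compact subgroup $K^p$ of $G(\bA_f^p)$, consider the profinite set
\[
\cX=G(\bQ)\backslash G(\bA_f)/K^p.
\]
Continuous functions on $\cX$ are the $p$-adic automorphic forms of tame level $K^p$, and they make up the completed cohomology of $G$ \cite{Em}. Its dual $\cO[[\cX]]$ is the completed homology. The inverse limit of the prime-to-$p$ Hecke algebras of all levels $K^pK_p$ acts faithfully on these spaces. It is called the big Hecke algebra, and we denote it by $\bT$.

Thus there are two ways for a system of Hecke eigenvalues to be $p$-adically automorphic: it can be a point of $\bT$, or it can belong to a $p$-adic eigenform. Congruence arguments, such as big $R=\bT$ theorems and the interpolation of functorial transfers, produce points of $\bT$. The $p$-adic Langlands program needs eigenforms, since it is the eigenspace that should correspond to the local Galois representation. At a finite level the two notions agree by linear algebra. At infinite level, the module $\cO[[\cX]]$ is not finitely generated over $\bT$ unless $G$ is a torus, and its faithfulness is not enough. For example, the ring $\bZ_p[[x]]$ acts faithfully on the Iwasawa algebra $\bZ_p[[u]]$ by $x=pu$, but no point with $|x|\geq |p|$ has an eigenvector in the dual. We know that the points of $\bT$ with non-zero eigenspaces are Zariski dense (see \cite[\S 2.2]{EP}). The problem is whether all points have this property.

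For elliptic modular forms, the $q$-expansion $\sum_n T_nq^n$ serves as a universal eigenform. When $G(\bQ_p)$ is a product of copies of $\GL_2(\bQ_p)$, the $p$-adic local Langlands correspondence provides a substitute. In this way Pan \cite{Pan}, working with definite quaternion algebras, extracted from the completed homology a finitely generated faithful $\bT$-module, and showed that $\bT$ is finite over the local pseudodeformation rings. For other groups, Gee-Newton \cite{GN} deduced the flatness of the completed homology over $\bT$ from a conjectural bound on the Gelfand-Kirillov dimension of the mod $p$ eigenspace. Their proof is by patching, and it requires a large residual image and smooth local deformation rings. The bound was proved for $\GL_2$ over unramified extensions of $\bQ_p$ and generic residual representations by Breuil-Herzig-Hu-Morra-Schraen \cite{BHHMS} and Hu-Wang \cite{HW}. Further bounds for $\GL_2$ and its inner forms were obtained recently by Sorgdrager \cite{So} and Dotto-Le Hung \cite{DL}. All these unconditional results concern forms of $\GL_2$.

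In this paper we solve the problem in arbitrary rank, without patching and without any condition on the residual representation. Let $N$ be the number of positive roots of $G$ over $\bar{\bQ}$, so that $\delta=\dim G-N$ is the dimension of a Borel subgroup. Our result is as follows.

\begin{thm}[Theorem \ref{main} and Corollary \ref{unitary}]\label{intromain}
Let $F$ be a CM field with maximal totally real subfield $F^+\neq\bQ$. Let $U$ be the unitary group of a totally definite hermitian space over $F$, and put $G=\mathrm{Res}_{F^+/\bQ}(U)$. If $p=2$, suppose that every place of $F^+$ above $2$ splits in $F$. Then the following holds for any tame level $K^p$.
\begin{enumerate}
\item For any complete Noetherian local domain $R$ and any continuous homomorphism $\lambda:\bT\to R$, there exists a non-zero continuous eigenform $\cX\to R$ with eigensystem $\lambda$. In particular, every $\Qpbar$-valued point of $\bT$ has a non-zero eigenspace in the completed cohomology.
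\item There exists a universal eigenform. Namely, there exists a continuous function $f:\cX\to\bT$ such that each Hecke operator acts on $f$ as the multiplication by its image in $\bT$ and no non-zero element of $\bT$ kills $f$.
\item Each local factor of $\bT$ is finite over the completed tensor product of the pseudodeformation rings at the places above $p$, and it is equidimensional of dimension $1+\delta$.
\end{enumerate}
\end{thm}

In fact, we prove these assertions for any $G$ satisfying two conditions. The condition (T) of \S\ref{SecTame} concerns the Lie algebra of $G$ over $\bQ_p$, and for a given $G$ it holds for almost all $p$. The condition (Gal) of \S\ref{SecMain} asks for Galois representations attached to classical eigenforms. For a general $G$ the latter is a conjecture, and we have to assume it. As an application, any transfer of classical eigenforms from another definite group to $G$ extends to all $p$-adic eigenforms (Corollary \ref{transfer}).

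We now describe the proof. Let $M$ be the localization of $\cO[[\cX]]$ at a maximal ideal of $\bT$. It is a free module over the Iwasawa algebra of a small open subgroup $H$ of $G(\bQ_p)$. We look for a power series ring $B=\cO[[y_1,\ldots,y_\delta]]$ of Hecke operators such that $M$ is a product of copies of $B$ and the Hecke algebra is finite over $B$. Once we have it, the coordinate functions $M\to B$ play the role of the coefficients of the $q$-expansion, and finitely many of them define a finitely generated faithful quotient of $M$. This last step is the usual way to see that a module is solid in the sense of Hochster \cite{Ho}.

To find $B$, we show that the fiber of $M$ at the closed point of the local pseudodeformation ring has dimension at most $N$ (Proposition \ref{fiber}). By Dospinescu-Pa\v{s}k\={u}nas-Schraen \cite{DPS1} and Pa\v{s}k\={u}nas-Quast \cite{PQ}, the center of the enveloping algebra acts through analytic functions of Hecke operators. As in \cite{AW,DPS2,So}, we take the symbols of these relations in a graded distribution algebra. We choose a radius at which two terms of the logarithm have the same size. The relations then say that a certain matrix polynomial, whose top coefficient is a Frobenius twist of its constant term, is nilpotent. We bound the dimension of this locus by adapting the theorem of Laumon \cite{Lau} and Ginzburg \cite{Gi} that the global nilpotent cone is isotropic (Proposition \ref{Wbound}).

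The finiteness over $B$ is proved by counting (Proposition \ref{finite}). On the one hand, the orbit method and a theorem of Harish-Chandra show that the Hecke algebra of level $H^{p^m}$ has rank $O(p^{m\delta})$. On the other hand, the coordinate functions $M\to B$ have a common modulus of continuity, and this forces any $J$ operators which are linearly independent over $B$ modulo $\varpi$ to contribute at least $cJp^{m\delta}$ to that rank for large $m$, with $c>0$ independent of $J$. This argument replaces the knowledge of the dimension of a patched deformation ring, and it is the reason why reducible residual representations cause no difficulty. Since we use the freeness of $M$ over the Iwasawa algebra, the proof does not apply as it stands when the completed homology is spread over several degrees.

The paper is arranged in the following way. Section \ref{SecIw} contains lemmata on modules over Iwasawa algebras, including the construction of $B$ from a bound on the special fiber. In Section \ref{SecNilp} we study nilpotent matrix polynomials, and in Section \ref{SecFiber} we deduce that bound. Section \ref{SecCount} is concerned with the counting argument. The main theorem is proved in Section \ref{SecMain}.

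\section{Lemmata on Iwasawa modules}\label{SecIw}

Until the end of \S\ref{SecCount}, we only need a connected reductive group $G$ over $\bQ_p$ which splits over $E$. Let $\frg$ be its Lie algebra and put $d=\dim\frg$, so that $d=N+\delta$. We normalize the valuation $v_p$ by $v_p(p)=1$.

\subsection{Valuations}\label{SecVal}

Fix a closed immersion $G\subseteq\GL_{n_0}$. Let $Y_1,\ldots,Y_d$ be a basis of $\frg$ whose $\bZ_p$-span $\frh$ satisfies
\begin{equation}\label{small}
\frh\subseteq p^2M_{n_0}(\bZ_p),\quad [\frh,\frh]\subseteq p^4\frh.
\end{equation}
Any basis has this property after multiplication by a large power of $p$. Then $H=\exp(\frh)$ is a uniform pro-$p$ group, with open normal subgroups $H_m=\exp(p^m\frh)$. Put $h_i=\exp(Y_i)$ and $u_i=h_i-1$. Every element of $H$ is uniquely written as $h^t=h_1^{t_1}\cdots h_d^{t_d}$ with $t\in\bZ_p^d$, and every element of $\Lambda=\cO[[H]]$ is uniquely a power series in the ordered monomials $u^\alpha=u_1^{\alpha_1}\cdots u_d^{\alpha_d}$ \cite[Chapters 4, 7 and 9]{DDMS}. We put $\bar{\Lambda}=k[[H]]$. The kernel $I_m$ of $\Lambda\to\cO[H/H_m]$ is generated by the elements $h_i^{p^m}-1$, which are congruent to $u_i^{p^m}$ modulo $p$.

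Let $\cR=\Lambda[[x_1,\ldots,x_s]]$, with central variables $x_j$. Fix rational numbers $\omega_1,\ldots,\omega_d\in[1,p)$ and write $\omega\cdot\alpha=\sum_i\omega_i\alpha_i$. For rational numbers $\eta>0$ and $0<\epsilon<p^{-2}$, we define
\[
w\Bigl(\sum_{\beta,\alpha}c_{\beta,\alpha}x^\beta u^\alpha\Bigr)=\min_{\beta,\alpha}\,\bigl(v_p(c_{\beta,\alpha})+\eta|\beta|+\epsilon\,\omega\cdot\alpha\bigr).
\]
This is a variant of the norms of Schneider-Teitelbaum \cite[\S 4]{ST}.

\begin{lem}\label{valuation}
The function $w$ is a valuation on $\cR$. The associated graded ring is the commutative polynomial ring $k[\Pi,X,U]$ in the initial forms $\Pi$, $X_j$, $U_i$ of $\varpi$, $x_j$, $u_i$. In particular, $\cR$ is Noetherian.
\end{lem}
\begin{proof}
By (\ref{small}), the group $H/H_3$ is a free $\bZ/p^3\bZ$-module with basis $h_1,\ldots,h_d$. Hence for $i<j$, the exponents of $h_jh_i$ and $h_ih_j$ are congruent modulo $p^3$. Since $(1+u)^{p^3}\equiv1+u^{p^3}\bmod p$, we have
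\[
w(u_ju_i-u_iu_j)\geq\min\{1,p^3\epsilon\}>2p\epsilon>w(u_iu_j).
\]
Give any product of the elements $\varpi,x_j,u_i$, in any order, the sum of the values of $w$ on its factors as its weight. The closed spans of the products of weight $\geq c$ form a multiplicative filtration which tends to zero. By the above inequality, each product is congruent to its ordered version modulo higher weight. As the weights form a discrete set, iterating this shows that the filtration is the one defined by $w$, and that its graded ring is as stated.
\end{proof}

We extend $w$ to the module $\cR^r$, with standard basis $\be_1,\ldots,\be_r$, by taking the minimum over the entries. The initial form of $f\neq0$ is denoted by $\ini_w(f)\in k[\Pi,X,U]^r$.

In the same way, the degree $\omega\cdot\alpha$ defines a filtration on $\bar{\Lambda}$ with graded ring $k[U]$. For a finitely generated $\bar{\Lambda}$-module $V$, let $\dim V$ be the Krull dimension of $\gr(V)$, for the filtration induced by any surjection $\bar{\Lambda}^r\to V$. It is the degree of growth of the length of $V/\frem_{\bar{\Lambda}}^jV$, and thus it does not depend on $\omega$. We use the following standard facts, valid for both left and right modules (see \cite[\S 5]{AB}).
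\begin{itemize}
\item[(D1)] The dimension of an extension is the maximum of the dimensions of the two pieces. The cokernel of an injective endomorphism of $V\neq0$ has dimension less than $\dim V$.
\item[(D2)] We have $\Ext^j_{\bar{\Lambda}}(V,\bar{\Lambda})=0$ for $j<d-\dim V$, and $\dim\Ext^j_{\bar{\Lambda}}(V,\bar{\Lambda})\leq d-j$ for any $j$.
\end{itemize}

\subsection{A division lemma}

For a non-zero $f\in\cR^r$, consider those terms $cx^\beta u^\alpha\be_l$ of $f$ for which the triple $(v_p(c),|\beta|,\omega\cdot\alpha)$ is minimal in the lexicographic order. We denote the sum of their initial forms by $\ini(f)\in k[\Pi,X,U]^r$. If finitely many elements $f$ are given, then we can choose $\eta$ in such a way that
\begin{equation}\label{lex}
\ini_w(f)=\ini(f)\quad\text{for all sufficiently small }\epsilon.
\end{equation}
Indeed, if $(a_1,a_2,a_3)$ is the minimal triple, it is enough to have $\eta a_2+\epsilon a_3<v_p(\varpi)$ and $\epsilon a_3<\eta$. By the lift of a monomial $\Pi^jX^\beta U^\alpha\be_l$, we mean the element $\varpi^jx^\beta u^\alpha\be_l$.

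\begin{lem}\label{division}
Let $\cN$ be a submodule of $\cR^r$ and $f_1,\ldots,f_h$ non-zero elements of $\cN$. Let $\mathcal{J}$ be the submodule of $k[\Pi,X,U]^r$ generated by the $\ini_w(f_i)$. Let $\Sigma$ be a set of monomials which is a $k$-basis of the quotient by $\mathcal{J}$.
\begin{enumerate}
\item\label{div1} Any $f\in\cR^r$ can be written as $f=\sum_iq_if_i+f'$ with $w(q_if_i)\geq w(f)$ and $w(f')\geq w(f)$, where $f'$ is a possibly infinite linear combination of the lifts of the elements of $\Sigma$ with Teichm\"{u}ller coefficients.
\item\label{div2} If $\mathcal{J}$ contains $\ini(f)$ for every non-zero $f\in\cN$, then it contains $\ini_w(f)$ for every such $f$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\ini_w(f)$ as the sum of an element of $\mathcal{J}$ and a combination of elements of $\Sigma$, both homogeneous of degree $w(f)$. Subtracting their lifts from $f$ increases $w$. Repeating this, we obtain (\ref{div1}).

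If $f\in\cN$, then $f'\in\cN$. If $f'$ were non-zero, then $\ini(f')$ would be a non-trivial combination of elements of $\Sigma$, which cannot lie in $\mathcal{J}$. Thus $f'=0$ under the assumption of (\ref{div2}), and this gives $\ini_w(f)\in\mathcal{J}$.
\end{proof}

\subsection{Systems of parameters}

Let $M$ be a non-zero free $\Lambda$-module with basis $\be_1,\ldots,\be_r$. Suppose that $P=\cO[[x_1,\ldots,x_s]]$ acts on $M$ through a continuous $\cO$-algebra homomorphism $P\to\End_\Lambda(M)$. Then $M$ is an $\cR$-module. Put $\bar{M}=M/\varpi M$. The first assertion below is a form of the miracle flatness of Gee-Newton \cite{GN}.

\begin{prop}\label{parameters}
Suppose $\dim M/\frem_PM\leq N$. Then there exists a local $\cO$-algebra homomorphism $B=\cO[[y_1,\ldots,y_\delta]]\to P$ with the following properties.
\begin{enumerate}
\item\label{par1} We have an isomorphism of topological $B$-modules $(\ell_\mu)_\mu:M\to\prod_\mu B$.
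\item\label{par2} Let $\frn$ be the maximal ideal of $\bar{B}=B/\varpi B$. We can choose the isomorphism so that, for some $\kappa>0$ independent of $\mu$ and some constants $c_\mu$, we have
\[
\ell_\mu(I_m\bar{M})\subseteq\frn^{j}\quad\text{whenever }0\leq j\leq\kappa p^m-c_\mu.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathfrak{b}$ be an ideal of $P$. Since $\mathfrak{b}\cR$ is generated by central elements, the Artin-Rees lemma holds for it. Hence any $\cR$-subquotient of a finite direct sum of copies of $\bar{M}$ which is killed by $\mathfrak{b}$ is a subquotient of a finite direct sum of copies of $\bar{M}/\mathfrak{b}^j\bar{M}$ for some $j$. By (D1), its dimension is at most $\dim\bar{M}/\mathfrak{b}\bar{M}$.

Suppose that $i<\delta$ and that we have found $y_1,\ldots,y_i\in\frem_P$ such that $V=\bar{M}/(y_1,\ldots,y_i)\bar{M}$ has dimension $\leq d-i$. Let $\frp$ be maximal among the annihilators in $P$ of non-zero elements of $V$. It is a prime ideal, and $V[\frp]$ is an $\cR$-submodule which is torsion free over $P/\frp$. Continuing with $V/V[\frp]$, we obtain a finite filtration of $V$ whose graded pieces $V_j$ are torsion free modules over $P/\frp_j$ for some primes $\frp_j$. Take $y_{i+1}\in\frem_P$ outside all the non-maximal $\frp_j$. If $\frp_j\neq\frem_P$, then (D1) gives $\dim V_j/y_{i+1}V_j\leq d-i-1$. If $\frp_j=\frem_P$, then $\dim V_j\leq N\leq d-i-1$ by the first paragraph. Thus we obtain $y_1,\ldots,y_\delta$ with $\dim\bar{M}/(y)\bar{M}\leq N$.

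The Koszul complex $K_\bullet$ of $y_1,\ldots,y_\delta$ on $\bar{M}$ is a complex of finite free $\bar{\Lambda}$-modules in degrees $[0,\delta]$. By the first paragraph, its homology has dimension $\leq N=d-\delta$. By (D2), the dual complex has cohomology only in degree $\delta$, where it equals the module $V'=\Ext^\delta_{\bar{\Lambda}}(H_0(K_\bullet),\bar{\Lambda})$ of dimension $\leq N$. Dualizing again, we get
\[
H_i(K_\bullet)=\Ext_{\bar{\Lambda}}^{\delta-i}(V',\bar{\Lambda})=0\quad(i>0).
\]
Hence $\mathrm{Tor}_1^B(k,M)=0$. By the topological Nakayama lemma, any family in $M$ which tends to zero and lifts a topological basis of $M/\frem_BM$ is a topological basis of $M$ over $B$. This proves (\ref{par1}).

For (\ref{par2}), we apply Lemma \ref{division} to the ring $\Lambda[[y_1,\ldots,y_\delta]]$. Write $M=\Lambda[[y]]^r/\cN$ and let $\bar{\cN}$ be the image of $\cN$ in $\bar{\Lambda}^r$. Choose $f_i\in\cN$ such that the initial forms of their images generate $\gr(\bar{\cN})\subseteq k[U]^r$. These initial forms are the $\ini(f_i)$, and we fix $\eta$ and $\epsilon$ with $\ini_w(f_i)=\ini(f_i)$. Let $\Sigma_0$ be a set of monomials which is a basis of $k[U]^r/\gr(\bar{\cN})$. Their lifts $\mu$ give a topological basis of $M/\frem_BM=\bar{\Lambda}^r/\bar{\cN}$, and thus of $M$. Let $\ell_\mu$ be the coordinates with respect to this basis.

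Taking for $\Sigma$ the set of products of elements of $\Sigma_0$ with monomials in $\Pi$ and $X$, we see from Lemma \ref{division} (\ref{div1}) that
\[
w(\ell_\mu(f))\geq w(f)-w(\mu)\quad\text{for any }f\in\Lambda^r=M.
\]
Any element of $I_m\bar{M}$ has a lift $f$ with $w(f)\geq\epsilon p^m$. Therefore (\ref{par2}) holds with $\kappa=\epsilon/\eta$ and $c_\mu=w(\mu)/\eta$.
\end{proof}

\section{Nilpotent matrix polynomials}\label{SecNilp}

In this section, we bound the dimension of a variety over an algebraic closure $\kbar$ of $k$. It will turn out to control the support of the graded module of the special fiber.

\subsection{An isotropy property}

Let $\cK$ be a field and $\Xi\in\gl_n(\cK)$. On the space $[\gl_n(\cK),\Xi]$ we have the Kirillov-Kostant form
\[
\langle v,v'\rangle_\Xi=\tr(Av'),\quad\text{where }v=[A,\Xi].
\]
It is independent of the choice of $A$, alternating and compatible with conjugation. For $c\in\cK^\times$ we have $\langle cv,cv'\rangle_{c\Xi}=c\langle v,v'\rangle_\Xi$.

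Let $\frs$ be a Lie subalgebra of $\gl_n(\cK)$ which contains $\Xi$ and on which the trace form is non-degenerate. Since $\gl_n(\cK)=\frs\oplus\frs^\perp$ as an $\frs$-module, we have
\begin{equation}\label{subalg}
[\gl_n(\cK),\Xi]\cap\frs=[\frs,\Xi].
\end{equation}
The form $\langle-,-\rangle_\Xi$ is non-degenerate on this subspace.

\begin{lem}\label{Springer}
Let $D$ and $D'$ be derivations of $\cK$. Suppose $\Xi=C\Xi'C^{-1}$ with $C\in\GL_n(\cK)$ and a strictly upper triangular matrix $\Xi'$. Put $\vartheta=C^{-1}DC$ and $\vartheta'=C^{-1}D'C$. Then $D\Xi$ and $D'\Xi$ lie in $[\gl_n(\cK),\Xi]$, and
\[
\langle D\Xi,D'\Xi\rangle_\Xi=\tr\bigl(\vartheta\,D'\Xi'-\vartheta'D\Xi'+\vartheta[\vartheta',\Xi']\bigr).
\]
\end{lem}
\begin{proof}
For any relation $\Xi=C\Xi'C^{-1}$ we have $D\Xi=C(D\Xi'+[\vartheta,\Xi'])C^{-1}$. Taking the Jordan form for $\Xi'$ gives the first assertion. Put $q(\Xi)=\langle D\Xi,D'\Xi\rangle_\Xi$. For any pair of conjugate nilpotent matrices, the same formula yields
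\[
q(\Xi)=q(\Xi')+\tr\bigl(\vartheta\,D'\Xi'-\vartheta'D\Xi'+\vartheta[\vartheta',\Xi']\bigr).
\]
The trace term vanishes if $C$ lies in the stabilizer of a partial flag of coordinate subspaces and $\Xi'$ lies in the nilpotent radical of its Lie algebra.

It remains to show $q(\Xi')=0$ for a strictly upper triangular $\Xi'$. By the Bruhat decomposition, conjugating $\Xi'$ by an upper triangular matrix makes the kernels of all its powers coordinate subspaces. By choosing a Jordan basis, we can then conjugate it into a matrix with entries in $\{0,1\}$ by an element of the stabilizer of these kernels. Neither step changes $q$, and the last matrix is killed by $D$.
\end{proof}

Now let $\frs\subseteq\gl_n(\kbar)$ be a Lie subalgebra on which the trace form is non-degenerate. Suppose that the adjoint action on $\frs$ of any element of $\frs$ has rank $\leq2N_0$. Let $e$ and $e'$ be positive integers with $p\nmid e'$, and $\zeta\in\kbar$ a primitive $e'$-th root of unity. Let $\theta$ be an automorphism of $\frs$ with $\theta^{e'}=1$ which preserves the trace form. Then the trace form is also non-degenerate on $\frs_0=\frs^\theta$. For an extension $\cK/\kbar$ and $\Xi\in\frs_{0,\cK}$, we put $\varrho(\Xi)=\dim_\cK[\frs_{0,\cK},\Xi]$. Derivations of $\cK$ are extended to $\cK(\tau)$ by $D\tau=0$.

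\begin{lem}\label{isotropy}
Let $\Xi(\tau)\in\frs\otimes\cK[\tau]$ be a nilpotent matrix of degree $\leq ee'$ in $\tau$ satisfying $\theta\Xi(\tau)=\Xi(\zeta\tau)$. Suppose that its coefficient $\Xi_\infty$ of $\tau^{ee'}$ is killed by every $D\in\Der_{\kbar}(\cK)$. Then we have
\[
\dim_\cK\{D\Xi\mid D\in\Der_{\kbar}(\cK)\}\leq eN_0+\frac{\varrho(\Xi(0))-\varrho(\Xi_\infty)}{2}.
\]
\end{lem}
\begin{proof}
Consider the $\cK$-vector space
\[
\cT=\{D\Xi+[A,\Xi]\mid D\in\Der_{\kbar}(\cK),\ A\in\frs_{0,\cK}\}.
\]
Any $v\in\cT$ is a polynomial of degree $\leq ee'$ with $\theta v(\tau)=v(\zeta\tau)$. Let $v_\infty$ be its coefficient of $\tau^{ee'}$. For $v,v'\in\cT$, put $q=\langle v,v'\rangle_\Xi\in\cK(\tau)$.

We claim that $q$ is a polynomial of degree $\leq ee'$, that its coefficient of $\tau^{ee'}$ is $\langle v_\infty,v'_\infty\rangle_{\Xi_\infty}$, and that $q(c)=\langle v(c),v'(c)\rangle_{\Xi(c)}$ for any $c\in\kbar$. If $v=[A,\Xi]$, this is clear from $q=\tr(Av')$. Thus we may assume $v=D\Xi$ and $v'=D'\Xi$. The local ring $\mathcal{V}$ of any closed point of $\bA^1_\cK$ is stable under $D$ and $D'$. By saturating a full flag stable under $\Xi$, we find $C\in\GL_n(\mathcal{V})$ such that $C^{-1}\Xi C$ is strictly upper triangular. Lemma \ref{Springer} shows $q\in\mathcal{V}$. At a point $c\in\kbar$, the evaluation commutes with the derivations, and the same lemma applied to $\Xi(c)$ and $C(c)$ gives the value of $q(c)$. Arguing similarly with $\tau^{-ee'}\Xi$ at infinity proves the rest of the claim.

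By (\ref{subalg}) we have $v(c)\in[\frs_\cK,\Xi(c)]$, and on this space the form is defined by the bracket and the trace form of $\frs$. Hence $q(\zeta c)=q(c)$, and $q$ is a polynomial of degree $\leq e$ in $\tau^{e'}$. Take $c_0=0,c_1,\ldots,c_e\in\kbar$ with distinct $e'$-th powers. Lagrange interpolation gives $\gamma_l\in\kbar^\times$ such that
\[
\langle v_\infty,v'_\infty\rangle_{\Xi_\infty}=\sum_{l=0}^e\gamma_l\langle v(c_l),v'(c_l)\rangle_{\Xi(c_l)}\quad\text{for any }v,v'\in\cT.
\]
In other words, the image of the map
\[
\cT\to[\frs_{0,\cK},\Xi_\infty]\oplus[\frs_{0,\cK},\Xi(0)]\oplus\bigoplus_{l=1}^e[\frs_\cK,\Xi(c_l)]
\]
sending $v$ to $(v_\infty,v(c_0),\ldots,v(c_e))$ is isotropic for a non-degenerate form. The map is injective, since any element of the kernel vanishes at the $ee'+1$ points $0$ and $\zeta^jc_l$. Thus we obtain
\[
2\dim_\cK\cT\leq\varrho(\Xi_\infty)+\varrho(\Xi(0))+2eN_0.
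\]
Finally, $v\mapsto v_\infty$ maps $\cT$ onto $[\frs_{0,\cK},\Xi_\infty]$ and kills every $D\Xi$. This yields the lemma.
\end{proof}

\subsection{Tame Lie algebras}\label{SecTame}

Let $L/\bQ_p$ be a finite extension and $\fra$ a reductive Lie algebra over $L$. We call $\fra$ tame if there exist a finite tamely ramified Galois extension $L'/L$ and an embedding of $L'$-Lie algebras $\fra\otimes_LL'\subseteq\gl_n(L')$ satisfying the following conditions.
\begin{itemize}
\item The lattice $\frl=(\fra\otimes_LL')\cap\gl_n(\cO_{L'})$ is stable under the action of $\Gal(L'/L)$ on $\fra\otimes_LL'$.
\item The trace form takes values in $L$ on $\fra$, and it is a perfect pairing on $\frl$.
\end{itemize}
There is no restriction on $L/\bQ_p$. We consider the following condition on $G$.
\begin{itemize}
\item[(T)] As a Lie algebra over $\bQ_p$, $\frg$ is a product of tame Lie algebras over finite extensions of $\bQ_p$.
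\end{itemize}

\begin{lem}\label{examples}
\begin{enumerate}
\item The Lie algebra $\gl_n(L)$ is tame. If $p$ is odd, so is the Lie algebra of the isometry group of any non-degenerate quadratic or symplectic space over $L$, or hermitian space over a quadratic extension of $L$.
\item Any connected reductive group over $\bQ$ which is compact at infinity satisfies {\rm (T)} for almost all $p$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\gl_n$ and in the symplectic case, take $L'=L$ and the standard representation. In the other cases, choose an orthogonal basis $v_i$ with $(v_i,v_i)=a_i\in L^\times$, and let $L'$ be the composite of all quadratic extensions of $L$. We use the basis $a_i^{-1/2}v_i$. The Galois group acts on matrices through its action on the entries, conjugation by diagonal sign matrices and, in the hermitian case, $A\mapsto-{}^t\!A$. Thus it preserves $\frl$. The lattice $\frl$ is either $\gl_n(\cO_{L'})$ or, with $p$ odd, the fixed part of an involution of $\gl_n(\cO_{L'})$ preserving the trace form. Hence this form is perfect on $\frl$.

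For the second assertion, take a faithful representation over $\bQ$. Its trace form is negative definite, so that $L=L'=\bQ_p$ works for almost all $p$.
\end{proof}

Let $\fra$ be tame and $N_\fra$ its number of positive roots. Let $e$ and $e'$ be the ramification indices of $L/\bQ_p$ and $L'/L$. We denote the residue fields of $L$ and $L'$ by $k_L$ and $k'$, and fix a uniformizer $\pi$ of $L'$. A generator $\theta$ of the inertia subgroup of $\Gal(L'/L)$ acts $k'$-linearly on $\bar{\frl}=\frl/\pi\frl\subseteq\gl_n(k')$, preserving the bracket and the trace form. The residue $\zeta$ of $\theta(\pi)/\pi$ is a primitive $e'$-th root of unity. Let $\nu\in(k')^\times$ be the residue of $\pi^{ee'}/p$.

Put $\fra_j=\fra\cap\pi^{-j}\frl$. Since $\cO_{L'}$ contains an element of trace one, taking $\Gal(L'/L)$-invariants is exact on semilinear $\cO_{L'}$-modules. Together with the Galois descent for $k'/k_L$, this shows that the multiplication by $\pi^j$ induces an isomorphism
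\begin{equation}\label{descent}
(\fra_j/\fra_{j-1})\otimes_{k_L}k'\simeq\bar{\frl}^{\,\theta=\zeta^j}.
\end{equation}
For $0\leq j<ee'$, lift an $\bF_p$-basis of $\fra_j/\fra_{j-1}$ to $\fra_j$. Since $p\fra_{ee'-1}=\fra_{-1}$, these lifts form a $\bQ_p$-basis $(Z_i)_i$ of $\fra$. Let $j_i$ be the index $j$ to which $Z_i$ belongs, and $\bar{Z}_i\in\bar{\frl}$ the reduction of $\pi^{j_i}Z_i$. For any embedding $\sigma:k'\to\kbar$ and variables $b=(b_i)_i$, we put
\begin{equation}\label{pencil}
\Xi_\sigma(b,\tau)=\sum_i\sigma(\bar{Z}_i)\,b_i\,\tau^{j_i}+\sigma(\nu)\,\tau^{ee'}\sum_{j_i=0}\sigma(\bar{Z}_i)\,b_i^p.
\end{equation}

\begin{prop}\label{Wbound}
Let $W_\fra$ be the variety of those $b$ with entries in $\kbar$ for which $\Xi_\sigma(b,\tau)$ is nilpotent for any $\sigma$ and any $\tau\in\kbar$. Then $\dim W_\fra\leq[L:\bQ_p]N_\fra$.
\end{prop}
\begin{proof}
Let $\cK$ be the function field of an irreducible component, and regard the $b_i$ as elements of $\cK$. Since $\kbar$ is perfect, the dimension of the component equals $\dim_\cK\Der_{\kbar}(\cK)$. Let $\sigma$ run over a set of embeddings which contains exactly one extension of each embedding of $k_L$. By (\ref{descent}), we have isomorphisms
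\begin{equation}\label{descent2}
(\fra_j/\fra_{j-1})\otimes_{\bF_p}\cK\simeq\bigoplus_\sigma\bar{\frl}^{\,\theta=\zeta^j}\otimes_{k',\sigma}\cK.
\end{equation}
Hence the $D\Xi_\sigma$ determine the $Db_i$, and the map $D\mapsto(D\Xi_\sigma)_\sigma$ is injective.

We apply Lemma \ref{isotropy} to $\frs=\bar{\frl}\otimes_{k',\sigma}\kbar$ and $\Xi_\sigma$. We can take $N_0=N_\fra$, since the minors of size $>2N_\fra$ of the adjoint action on $\frl$ vanish identically. Derivations kill the top coefficient, because they kill $b_i^p$. Summing over $\sigma$, we obtain
\[
\dim_\cK\Der_{\kbar}(\cK)\leq[L:\bQ_p]N_\fra+\frac{1}{2}\sum_\sigma\bigl(\varrho(\Xi_\sigma(b,0))-\varrho(\Xi_{\sigma,\infty})\bigr).
\]
For $j=0$, (\ref{descent2}) is an isomorphism of Lie algebras. Thus $\sum_\sigma\varrho(\Xi_\sigma(b,0))$ and $\sum_\sigma\varrho(\Xi_{\sigma,\infty})$ are the ranks of the adjoint actions of $\sum_{j_i=0}Z_i\otimes b_i$ and $\sum_{j_i=0}Z_i\otimes b_i^p$ on $(\fra_0/\fra_{-1})\otimes_{\bF_p}\cK$. The matrix of the latter is obtained from that of the former by applying the Frobenius map of $\cK$. Hence the two ranks agree, and the proposition follows.
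\end{proof}

\section{Dimension of the special fiber}\label{SecFiber}

In this section we assume (T). The bases $(Z_i)_i$ of the factors of $\frg$ together form a basis of $\frg$. The forms $\mathrm{Tr}_{L/\bQ_p}\tr(ZZ')$ on the factors define a non-degenerate invariant form on $\frg$. We take for $(Y_i)_i$ the dual basis, multiplied by a power of $p$ so that (\ref{small}) holds, and we put
\[
\omega_i=1+\frac{(p-1)j_i}{ee'}\in[1,p),
\]
where $e$ and $e'$ refer to the factor containing $Z_i$. We use the notation of \S\ref{SecIw} for these choices. Let $\hat{\Lambda}$ and $\hat{\cR}$ be the completions of $\Lambda[1/p]$ and $\cR[1/p]$ with respect to $w$.

Let $V$ be an irreducible algebraic representation of $G$ over $E$. By (\ref{small}), it has an $H$-stable lattice on which every $u_i$ is divisible by $p$. Thus $\hat{\Lambda}$ acts continuously on $V$, and $\partial_i=\log(1+u_i)\in\hat{\Lambda}$ acts as $Y_i$. Let $\cZ$ be the center of the enveloping algebra of $\frg\otimes_{\bQ_p}E$. We denote by $z_V$ the scalar by which $z\in\cZ$ acts on $V$.

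\begin{lem}\label{density}
An element of $\hat{\Lambda}$ which kills every $V$ is zero.
\end{lem}
\begin{proof}
Write the element as $\sum_\alpha c_\alpha u^\alpha$, so that $v_p(c_\alpha)+p\epsilon|\alpha|$ is bounded below. The Mahler coefficients $f_\alpha$ of any $f\in\cO\langle t_1,\ldots,t_d\rangle$ are divisible by $\alpha!$, and $v_p(\alpha!)\geq|\alpha|/p-d$. Since $\epsilon<p^{-2}$, the formula $f\mapsto\sum_\alpha c_\alpha f_\alpha$ defines a continuous linear form on $E\langle t\rangle$. By assumption it kills the matrix coefficients of every $V$, regarded as functions of $t$ via $h^t$. These span the image of the coordinate ring of $G_E$.

The closure of this image contains the coordinates of $\log(h^t)$ with respect to $(Y_i)_i$. By the Campbell-Hausdorff formula and (\ref{small}), the $i$-th coordinate lies in $t_i+p\bZ_p\langle t\rangle$. Hence the image is dense in $E\langle t\rangle$. Evaluating the linear form at $\binom{t}{\alpha}$, we obtain $c_\alpha=0$.
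\end{proof}

Let $M$ and $P$ be as in Proposition \ref{parameters}, but without the assumption on the dimension. Let $P^\an$ be the ring of rigid analytic functions over $E$ on the open unit polydisc with coordinates $x_1,\ldots,x_s$. It acts on the finite dimensional space $\Hom_\Lambda(M,V)$, since the $x_j$ are topologically nilpotent there.

\begin{prop}\label{fiber}
Suppose that for any $z\in\cZ$, there exists a monic polynomial $\Psi\in P^\an[T]$ such that $\Psi(z_V)$ kills $\Hom_\Lambda(M,V)$ for every $V$. Then $\dim M/\frem_PM\leq N$.
\end{prop}
\begin{proof}
Write $M=\cR^r/\cN$. Choose $f_1,\ldots,f_h\in\cN$ such that the submodule $\mathcal{J}$ generated by the $\ini(f_i)$ contains $\ini(f)$ for every non-zero $f\in\cN$. Since $M$ is $\varpi$-torsion free, we may assume that no $f_i$ is divisible by $\varpi$, so that $\ini(f_i)\in k[X,U]^r$. Fix $\eta$ such that (\ref{lex}) holds for the $f_i$, and put
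\[
\epsilon=\frac{1}{p^m(p-1)},\quad w_0=\frac{1}{p-1}-m.
\]
Here $m$ is a large integer, on which we impose finitely many lower bounds in the course of the proof. By Lemma \ref{division} (\ref{div2}), the $w$-initial form of any non-zero element of the closure $\hat{\cN}$ of $\cN[1/p]$ in $\hat{\cR}^r$ lies in $\mathcal{J}[1/\Pi]$.

First we produce elements of $\hat{\cN}$. For $z\in\cZ$, let $\hat{z}\in\hat{\Lambda}$ be obtained by writing $z$ in the Poincar\'{e}-Birkhoff-Witt basis and replacing $Y_i$ with $\partial_i$. It acts on $V$ as $z_V$. Write $\Psi=\sum_a\psi_aT^a$, and define $A_j\in M_r(\Lambda)$ by $x_j\be_l=\sum_{l'}(A_j)_{l,l'}\be_{l'}$ in $M$. The matrices $A_j$ commute, and some power of each has entries in the maximal ideal of $\Lambda$. Thus $\psi_a(A)$ converges in $M_r(\hat{\Lambda})$. By assumption, $\sum_a\hat{z}^a\psi_a(A)$ kills $V^r=\Hom_\Lambda(M,V)$ for every $V$, and it is zero by Lemma \ref{density}. Since $x^\beta\be_l-\sum_{l'}(A^\beta)_{l,l'}\be_{l'}$ lies in $\cN$ for any $\beta$, we obtain
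\begin{equation}\label{relation}
\sum_a\hat{z}^a\psi_a(x)\,\be_l\in\hat{\cN}\quad\text{for any }l.
\end{equation}
Note that $w(\psi_a(x))$ does not depend on $m$.

Next we compute the initial form of $\partial_i=\sum_{a\geq1}(-1)^{a-1}u_i^a/a$. Only the terms with $a=p^j$ can have the minimal valuation. The valuation of such a term is $p^j\epsilon\omega_i-j$, and it increases by $p^{j-m}\omega_i-1$ when $j$ is replaced with $j+1$. Hence the minimum is attained exactly at $j=m$ if $j_i>0$, and at $j=m,m+1$ if $j_i=0$. Writing $\mathbf{p}=\ini_w(p)$, we have $w(\partial_i)=w_0+j_i/(ee')$ and
\begin{equation}\label{logsymbol}
\mathbf{p}^m\,\ini_w(\partial_i)=\begin{cases}U_i^{p^m}&(j_i>0),\\ U_i^{p^m}+\mathbf{p}^{-1}U_i^{p^{m+1}}&(j_i=0).\end{cases}
\end{equation}

Fix a factor $\fra$ of $\frg$, an embedding $\sigma:L'\to E$ and an integer $c$ with $1\leq c\leq n$. We also write $\sigma$ for the induced embedding of $k'$. Let $\phi_c$ be the coefficient of the characteristic polynomial which is homogeneous of degree $c$. The element $\phi_c(\sum_i\sigma(Z_i)Y_i)$ of the symmetric algebra of $\frg\otimes E$, where $i$ runs over the indices belonging to $\fra$, is $\frg$-invariant. Let $z\in\cZ$ be its symmetrization.

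The matrices $\sigma(\pi^{j_i}Z_i)$ are integral, and each $\sigma(\pi)^{-j_i}\partial_i$ has valuation $w_0$. The terms of $\hat{z}$ of degree less than $c$ in the $\partial_i$ have valuation at least $(c-1)w_0-C$ with a constant $C$ independent of $m$, and this exceeds $cw_0$ for large $m$. Thus $w(\hat{z})\geq cw_0$. Put $\tau=\ini_w(\sigma(\pi))^{-1}$, so that $\mathbf{p}^{-1}=\sigma(\nu)\tau^{ee'}$. Comparing (\ref{logsymbol}) with (\ref{pencil}), we see that the class of $\hat{z}$ in degree $cw_0$ is $\mathbf{p}^{-cm}\Phi$, where
\[
\Phi=\phi_c\bigl(\Xi_\sigma((U_i^{p^m})_i,\tau)\bigr)\in k[\Pi^{\pm1},U].
\]
For large $m$, the terms of (\ref{relation}) with $a<\deg\Psi$ have valuation greater than $cw_0\deg\Psi$. Therefore $\Phi^{\deg\Psi}\be_l\in\mathcal{J}[1/\Pi]$ for any $l$.

Putting $X=0$ sends $\ini(f_i)$ either to zero or to the initial form of the image of $f_i$ in $\bar{\Lambda}^r$. Hence $\gr(M/\frem_PM)[\Pi^{\pm1}]$ is a quotient of $k[\Pi^{\pm1},X,U]^r/\mathcal{J}[1/\Pi]$, and $\Phi$ is nilpotent on it. We can use the same $m$ for all $\fra$, $\sigma$ and $c$. Since $\tau$ is a non-constant monomial in $\Pi^{-1}$, it follows that the finite map $(U_i)_i\mapsto(U_i^{p^m})_i$ sends the support of $\gr(M/\frem_PM)$ into $\prod_\fra W_\fra$. By Proposition \ref{Wbound}, this product has dimension at most $\sum_\fra[L:\bQ_p]N_\fra=N$.
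\end{proof}

\section{Commuting endomorphisms}\label{SecCount}

Here we show that the ring $B$ of Proposition \ref{parameters} is, up to a finite extension, as large as a ring of Hecke operators can be.

\subsection{The sum of character degrees}

\begin{lem}\label{degrees}
There exists a constant $C$ such that $\sum_\chi\chi(1)\leq Cp^{m\delta}$ for any $m\geq1$, where $\chi$ runs over the irreducible complex characters of $H/H_m$.
\end{lem}
\begin{proof}
Put $H'=\exp(2\frh)$, which equals $H$ if $p$ is odd. We use the orbit method for uniform groups in the following form (\cite[\S 2]{JZ} and \cite[\S 2]{BS}, both of which include the case $p=2$). For any continuous irreducible character $\chi$ of $H$, there exists an $H$-orbit $\Omega$ in the Pontryagin dual of $2\frh$ such that
\[
\chi(\exp Y)=\frac{\chi(1)}{\sharp\Omega}\sum_{\xi\in\Omega}\xi(Y)\quad\text{for any }Y\in2\frh.
\]
The map $\exp$ preserves the Haar measure. Since $\chi|_{H'}$ has norm at least one, we have $\chi(1)^2\geq\sharp\Omega$. Restricting the regular character of $H/H_m$ to $H'$, we see that the orbits which occur for this group consist of characters of $2\frh/p^m\frh$, and that the sum of $\chi(1)^2$ over those $\chi$ which correspond to a given $\Omega$ is $[H:H']\sharp\Omega$. Hence
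\begin{equation}\label{orbitsum}
\sum_\chi\chi(1)\leq[H:H']\sum_\Omega(\sharp\Omega)^{1/2}=[H:H']\sum_\xi(\sharp H\xi)^{-1/2},
\end{equation}
where $\xi$ runs over the characters of $2\frh/p^m\frh$.

Fix a non-degenerate invariant symmetric form $(-,-)$ on $\frg$, and let $\frh^\vee$ be the dual lattice of $\frh$. Fix a character $\psi$ of $\bQ_p$ with kernel $\bZ_p$. For $Z\in\frh^\vee$, put $\xi_Z(Y)=\psi(p^{-m}(Z,Y))$. Then $Z\mapsto\xi_Z$ is a homomorphism onto the group of such $\xi$. For $Y\in\frh$, the map $\mathrm{Ad}(\exp Y)-1$ is the product of $\ad(Y)$ and an automorphism of $\frh$. Thus $\exp(Y)$ fixes $\xi_Z$ if and only if $2[Z,Y]\in p^m\frh^\vee$, and $\sharp H\xi_Z$ is the order of the image of
\[
2\,\ad(Z):\frh\to\frh^\vee/p^m\frh^\vee.
\]
By the theory of elementary divisors, this order is at least $p^{2Nm}$ times the largest absolute value of a minor of size $2N$ of $2\,\ad(Z):\frh\to\frh^\vee$. The Weyl discriminant $\Delta(Z)$ is the trace of $\ad(Z)$ on $\bigwedge^{2N}\frg$, taken as an exterior power of linear maps, so it is a fixed linear combination of these minors. Hence $\sharp H\xi_Z\geq c\,p^{2Nm}|\Delta(Z)|$ with a constant $c>0$. Therefore (\ref{orbitsum}) is bounded by a constant multiple of
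\[
p^{md}\,p^{-Nm}\int_{\frh^\vee}|\Delta(Z)|^{-1/2}dZ.
\]
The function $|\Delta|^{-1/2}$ is locally integrable on $\frg$. This is Harish-Chandra's theorem \cite[Theorem 15]{HC}, transferred from a neighborhood of the unit of $G(\bQ_p)$ by the exponential map and homogeneity. Since $d-N=\delta$, the lemma follows.
\end{proof}

\subsection{A finitely generated faithful quotient}

\begin{prop}\label{finite}
Let $M$, $P$ and $B$ be as in Proposition \ref{parameters}. Let $\bT$ be a commutative $\cO$-subalgebra of $\End_\Lambda(M)$ which contains the image of $P$ and acts semisimply on $(M/I_mM)[1/p]$ for any $m$.
\begin{enumerate}
\item\label{fin1} The $B$-module $\bT$ is finitely generated and torsion free.
\item\label{fin2} There exists a continuous $\bT$-linear surjection from $M$ to a finitely generated faithful $\bT$-module $Q$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\tilde{\bT}=\End_\Lambda(M)\cap\bT[1/p]$. We identify the $B$-module $\End_\Lambda(M)$ with $M^r$ by $t\mapsto(t\be_l)_l$. Then $\tilde{\bT}/\varpi\tilde{\bT}$ is a $\bar{B}$-submodule of $\bar{M}^r$, and the latter is a product of copies of $\bar{B}$ with coordinates $t\mapsto\ell_\mu(t\be_l)$.

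After the extension of scalars to $\Qpbar$, the image of $\tilde{\bT}$ in $\End(M/I_mM)$ becomes a commutative semisimple subalgebra of
\[
\End_H(\Qpbar[H/H_m]^r)\simeq\prod_\chi M_{r\chi(1)}(\Qpbar).
\]
Thus its rank over $\cO$ is at most $r\sum_\chi\chi(1)$. By Lemma \ref{degrees}, we obtain
\begin{equation}\label{upper}
\dim_k\mathrm{Im}\bigl(\tilde{\bT}\to(\bar{M}/I_m\bar{M})^r\bigr)\leq rCp^{m\delta}.
\end{equation}

Let $t_1,\ldots,t_J\in\tilde{\bT}/\varpi\tilde{\bT}$ be linearly independent over $\bar{B}$. We can find $J$ coordinates $\ell'_i(t)=\ell_{\mu_i}(t\be_{l_i})$ such that $g=\det(\ell'_i(t_j))\in\bar{B}$ is non-zero. Suppose $\sum_ja_jt_j\in(I_m\bar{M})^r$ with $a_j\in\bar{B}$. By Proposition \ref{parameters} (\ref{par2}) and Cramer's rule, the $\frn$-adic order of $ga_j$ is at least $\kappa p^m-\max_ic_{\mu_i}-1$. Hence the order of each $a_j$ is at least $\kappa p^m-c$, where $c$ may depend on $t_1,\ldots,t_J$ but not on $m$. It follows that the left-hand side of (\ref{upper}) is at least
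\[
J\dim_k\bigl(\bar{B}/\frn^{\lfloor\kappa p^m-c\rfloor}\bigr)=J\,\frac{(\kappa p^m)^\delta}{\delta!}\,(1+o(1))\quad(m\to\infty).
\]
Therefore $J\leq rC\kappa^{-\delta}\delta!$.

Take a family $t_1,\ldots,t_J$ with $J$ maximal. Since $\tilde{\bT}/\varpi\tilde{\bT}$ is torsion free of rank $J$ over $\bar{B}$, the map $(\ell'_i)_i:\tilde{\bT}\to B^J$ is injective modulo $\varpi$. As $\tilde{\bT}$ is $\varpi$-adically separated and $B$ is $\varpi$-torsion free, the map itself is injective. This proves (\ref{fin1}).

Let $Q$ be the image of the continuous $\bT$-linear map
\[
M\to\Hom_B(\bT,B)^J,\quad v\mapsto\bigl(t\mapsto\ell_{\mu_i}(tv)\bigr)_i.
\]
It is finitely generated by (\ref{fin1}). If $t\in\bT$ kills $Q$, then $\ell'_i(t)=\ell_{\mu_i}(t\be_{l_i})=0$ for any $i$, and thus $t=0$.
\end{proof}

\section{Existence of eigenforms}\label{SecMain}

We return to a connected reductive group $G$ over $\bQ$ with $G(\bR)$ compact. Let $S$ be a finite set of primes containing $p$ such that $K^p$ is the product of its component at $S$ and hyperspecial subgroups outside $S$. Let $\cH$ be the spherical Hecke algebra outside $S$ with coefficients in $\cO$, or more generally an $\cO$-subalgebra of it. It acts on functions on $\cX$, and by transposition on $\cO[[\cX]]$.

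Let $H\subseteq G(\bQ_p)$ be an open uniform subgroup. It acts on $\cX$ with finitely many orbits and finite stabilizers. Since $H$ is torsion free, $\cO[[\cX]]$ is a finite free module over $\Lambda=\cO[[H]]$. The big Hecke algebra $\bT$ is the closure of the image of $\cH$ in $\End_\Lambda(\cO[[\cX]])$. It is a commutative profinite ring with finitely many idempotents, and thus a finite product of local rings $\bT_\frem$. We take $E$ so large that their residue fields are $k$.

For an irreducible algebraic representation $V$ and an open subgroup $H'\subseteq H$, the space $\Hom_{\cO[[H']]}(\cO[[\cX]],V)$ is that of classical algebraic automorphic forms of weight $V$ and level $K^pH'$. The action of $\bT$ on it is semisimple, since the space of automorphic forms on the compact quotient $G(\bQ)\backslash G(\bA)$ is semisimple. We call an eigensystem $x:\bT\to\Qpbar$ occurring in such a space a classical point of weight $V$. The classical points of trivial weight already separate the elements of $\bT$. Hence $\bT$ is reduced, and it is the closure of the image of $\cH$ in $\prod_x\Qpbar$.

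We consider the following condition, which is a weak form of the conjecture of Buzzard-Gee \cite{BG}.
\begin{itemize}
\item[(Gal)] There exist a number field $F$, an integer $n'$ and, for each classical point $x$, a continuous representation $\rho_x:\Gal(\bar{F}/F)\to\GL_{n'}(\Qpbar)$ unramified outside a finite set independent of $x$, with the following properties.
\begin{enumerate}
\item[(a)] For any $v$ in a set of places of $F$ of density one, there exists a polynomial in $\cH[T]$ whose image under every $x$ is the characteristic polynomial of $\rho_x(\mathrm{Frob}_v)$.
\item[(b)] For any $\sigma:F\to\Qpbar$, there exists a monic polynomial $S_\sigma\in\cZ[T]$ such that, whenever $x$ is of weight $V$, the $\sigma$-Hodge-Tate-Sen weights of $\rho_x$ are the roots, with multiplicities, of the specialization of $S_\sigma$ at $V$. Moreover, $\cZ$ is integral over the $E$-subalgebra $\cZ_0$ generated by the coefficients of all the $S_\sigma$.
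\end{enumerate}
\end{itemize}
Assume (Gal). By (a) and the Chebotarev density theorem, the $\rho_x$ glue to a continuous $\bT$-valued determinant \cite[Example 2.32]{Che}. For $v\mid p$, consider the restriction to $\Gal(\bar{F}_v/F_v)$ of its reduction modulo $\frem$. The universal deformation ring of this determinant is Noetherian \cite[\S 3.1]{Che}. We denote by $R^\loc_\frem$ the completed tensor product of these rings over $\cO$. It comes with a continuous homomorphism $R_\frem^\loc\to\bT_\frem$.

\begin{thm}\label{main}
Suppose that {\rm (T)} and {\rm (Gal)} hold.
\begin{enumerate}
\item\label{main1} Let $R$ be a complete Noetherian local domain and $\lambda:\bT\to R$ a continuous homomorphism. Then there exists a non-zero continuous function $f:\cX\to R$ satisfying $tf=\lambda(t)f$ for any $t\in\cH$. In particular, any $\cO$-algebra homomorphism $\bT\to\Qpbar$ is the eigensystem of a non-zero $p$-adic automorphic form.
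\item\label{main2} There exists a continuous function $f:\cX\to\bT$ such that any $t\in\cH$ acts on $f$ as the multiplication by its image in $\bT$, and no non-zero element of $\bT$ kills $f$.
\item\label{main3} Each $\bT_\frem$ is finite over $R_\frem^\loc$ and equidimensional of dimension $1+\delta$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $H$ as in \S\ref{SecFiber}. Since $\Lambda$ is local, the direct summand $M=\cO[[\cX]]_\frem$ is free. Choose a surjection $P=\cO[[x_1,\ldots,x_s]]\to R^\loc_\frem$, and let $P$ act on $M$ through $\bT_\frem$.

Let us check the assumption of Proposition \ref{fiber}. By \cite[Theorem 1.1]{PQ} for the group $\GL_{n'}$, for any continuous family of determinants of $\Gal(\bar{F}_v/F_v)$ over a rigid analytic space, the coefficients of the Sen polynomials of the associated representations are the values of analytic functions on this space. We apply this to the generic fiber of $R^\loc_\frem$. It is a closed analytic subspace of the open unit polydisc, and by Kiehl's Theorem B \cite{Ki} its analytic functions lift to $P^\an$. Thus (b) shows that for any $z\in\cZ_0$, there exists an element of $P^\an$ whose value is $z_V$ at every classical point of $\bT_\frem$ of weight $V$, for every $V$. By semisimplicity, this element acts on $\Hom_\Lambda(M,V)$ as $z_V$. For an arbitrary $z\in\cZ$, we obtain $\Psi$ from an integral equation of $z$ over $\cZ_0$ by replacing its coefficients with such elements.

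Hence $\dim M/\frem_PM\leq N$, and Propositions \ref{parameters} and \ref{finite} apply to $\bT_\frem$. This ring is finite and torsion free over the $(1+\delta)$-dimensional domain $B$, and the map $B\to\bT_\frem$ factors through $R_\frem^\loc$. This gives (\ref{main3}). Taking the sum over $\frem$, we also obtain a continuous $\bT$-linear surjection $\cO[[\cX]]\to Q$ to a finitely generated faithful $\bT$-module.

Let $\lambda$ be as in (\ref{main1}). The support of $Q$ is the whole of $\mathrm{Spec}(\bT)$, so that $Q\otimes_{\bT,\lambda}R$ is a finitely generated $R$-module of positive rank. Thus there exists a non-zero $\bT$-linear map $Q\to R$, which is continuous since $Q$ is finitely generated. We define $f$ as the composite
\[
\cX\to\cO[[\cX]]\to Q\to R,
\]
where the first map is given by the Dirac measures. It is a continuous eigenform with eigensystem $\lambda$. It is non-zero because the Dirac measures span a dense submodule. By (\ref{main3}), any $\cO$-algebra homomorphism $\bT\to\Qpbar$ is a continuous map to the integer ring of a finite extension of $E$, and the last assertion of (\ref{main1}) follows.

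Finally, the total ring of fractions of $\bT$ is a finite product of fields, over each of which $Q$ is non-zero. Clearing denominators, we find a $\bT$-linear map $Q\to\bT$ whose image lies in no minimal prime. Since $\bT$ is reduced, the annihilator of this image is zero. The resulting function $\cX\to\bT$ satisfies (\ref{main2}).
\end{proof}

\begin{cor}\label{unitary}
The conclusions of Theorem \ref{main} hold for the group $G=\mathrm{Res}_{F^+/\bQ}(U)$ and the prime $p$ of Theorem \ref{intromain}, for any $\cH$ containing the spherical Hecke operators at almost all places of $F^+$ which split in $F$.
\end{cor}
\begin{proof}
The Lie algebra $\frg$ is the product of the Lie algebras of $U$ over the completions of $F^+$ above $p$. Thus (T) follows from Lemma \ref{examples}.

Let $n'$ be the dimension of the hermitian space. By \cite[Theorem 2.3]{Gue}, which rests on the base change theorem of Labesse \cite[Corollaire 5.3]{Lab}, each classical point has an $n'$-dimensional representation $\rho_x$ of $\Gal(\bar{F}/F)$ with the following properties. It is unramified outside $S$. At the places split over $F^+$, which have density one, the characteristic polynomial of the Frobenius is the usual Hecke polynomial. Its $\sigma$-Hodge-Tate weights are, up to the sign convention, $a_{\sigma,j}+n'-j$ for $1\leq j\leq n'$, where $(a_{\sigma,j})_j$ is the highest weight of $V$ at $\sigma$. By the Harish-Chandra isomorphism, the elementary symmetric functions of these weights are the values at $V$ of a set of generators of $\cZ$. Hence (Gal) holds with $\cZ_0=\cZ$.
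\end{proof}

We close with the application to functoriality. Let $G'$ be another connected reductive group over $\bQ$ which is compact at infinity, with a tame level and associated objects $\cX'$, $\cH'$ and $\bT'$. We do not assume (T) or (Gal) for $G'$.

\begin{cor}\label{transfer}
Suppose that $G$ satisfies {\rm (T)} and {\rm (Gal)}. Let $\iota:\cH\to\cH'$ be an $\cO$-algebra homomorphism such that $x'\circ\iota$ comes from a classical point of $\bT$ for any classical point $x'$ of $\bT'$. Let $E'/E$ be a finite extension. If $\lambda':\cH'\to E'$ is the eigensystem of a non-zero continuous function $\cX'\to E'$, then $\lambda'\circ\iota$ is the eigensystem of a non-zero continuous function $\cX\to E'$.
\end{cor}
\begin{proof}
Since $\bT$ and $\bT'$ are the closures of the images of $\cH$ and $\cH'$ in the products over their classical points, $\iota$ extends to a continuous homomorphism $\bT\to\bT'$. The action on the given eigenform extends $\lambda'$ to a continuous homomorphism $\bT'\to\cO_{E'}$. Applying Theorem \ref{main} (\ref{main1}) to the composite, we obtain the corollary.
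\end{proof}

\end{document}
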